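\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\mm}{{\mathbf m}}
\newcommand{\tq}{{\widetilde q}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{Corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[$4$-Selmer groups]{$4$-Selmer groups of elliptic curves \\ with a marked point}
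\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that when the elliptic curves over $\Q$ with a marked point are
ordered by height, the average size of the $4$-Selmer group is at most
$28$, which is the predicted value. The proof uses a minimisation
theorem to turn Selmer elements into lattices over quadratic orders,
and then counts them using the equidistribution of these lattices.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$. Its $n$-Selmer group is a
finite group containing $E(\Q)/nE(\Q)$, and one would like to know how
large it is on average. For the family of all elliptic curves the
expected answer is $\sigma(n)$, the sum of the divisors of $n$; see
\cite{BS4,PR,BKLPR}. Bhargava and Shankar proved this for $n\le5$.

The same heuristics suggest that a marked point should multiply the
average by $n$. Following Bhargava and Ho \cite{BH2} we consider the
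curves
\[ E_a:\quad y^2+a_3y=x^3+a_2x^2+a_4x, \qquad P=(0,0), \]
and write $\EE(T)$ for the set of $a=(a_2,a_3,a_4)\in\Z^3$ with
$|a_i|\le T^i$ and discriminant $\Delta\ne0$. Thus
$\#\EE(T)\sim8T^9$. It is shown in \cite{BH2} that the average size of
$\Sel_n(E_a)$ is at most $6$ for $n=2$, and is $12$ for $n=3$. We know
of no earlier proof that it is finite for any $n\ge4$. In this article
we prove the predicted upper bound for $n=4$.

\begin{thm}\label{main}
We have
\[ \limsup_{T\to\infty}\frac1{\#\EE(T)}\sum_{a\in\EE(T)}\#\Sel_4(E_a)\le28. \]
\end{thm}

\begin{Corollary}\label{cor}
For $r\ge3$, the curves $E_a$ of rank at least $r$ have upper density
at most $16/(4^r-2^{r+1})$.
\end{Corollary}

For every $r\ge3$ this improves on the bound $9/(3^r-3)$ given by the
$3$-Selmer average. We do not prove the matching lower bound in
Theorem~\ref{main}; see Remark~\ref{lower}.

The averages quoted above were found by counting orbits in coregular
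representations. A $4$-Selmer element is given by a pencil of quadrics
in $\PP^3$, and there are about $T^{10}$ orbits of pencils of the
relevant size \cite{BS4}. One might therefore try to pick out those
whose Jacobian has a marked point. However there should only be about
$T^9$ of these, and they are singled out by a Diophantine condition:
the determinant of the pencil must have the form $F_2^2-4F_1F_3$ for
some binary quadratic forms $F_i$.

We instead fix $F_1$. The pencil is then a quadratic form of square
determinant over the order defined by $F_1$, and so comes from four
vectors in a unimodular lattice over this order. There are about $T^3$
orders, and about $T^6$ lattices for each. A typical lattice contains
only a bounded number of the vectors we want, so there is no asymptotic
formula for a single lattice. We show that the lattices equidistribute
among all lattices in $\R^8$, and that those far up in the cusp account
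for few Selmer elements.

Fibring a Selmer problem over one coefficient of a covariant is an idea
of Bhargava, Shankar and Swaminathan \cite{BSS}, and the use of
homogeneous dynamics for representations of quadratic forms is due to
Ellenberg and Venkatesh \cite{EV}. Our equidistribution comes from a
theorem of Wieser \cite{W}, which extends \cite{EMV}. The final volume
calculation follows \cite{BS4,Po}.

In Section~\ref{sec:models} we define our models and prove a
minimisation theorem. The lattices are introduced in
Section~\ref{sec:lattices}. We bound the contribution of the cusp in
Section~\ref{sec:cusp}, prove equidistribution in
Section~\ref{sec:equi}, and complete the count in
Section~\ref{sec:count}. We write $X\lesssim X'$ if
$X\ll_\varepsilon T^\varepsilon X'$ for every $\varepsilon>0$. The Gram
matrix of a quadratic form is its matrix of second derivatives.

\section{Pencils of quadrics and $(2,2)$-forms}\label{sec:models}

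A {\em pencil} is a quadratic form $Q$ in $z_1,\ldots,z_4$ whose
coefficients $Q_{ij}$ are linear forms in $x_1,x_2$. Its Gram
determinant is a binary quartic $G$, with the usual invariants $I$ and
$J$. If $G$ is separable then $Q$ defines a genus one curve in $\PP^3$,
with Jacobian $E:y^2=x^3-\frac I3x-\frac J{27}$. The group
\[ \GG_4=\{(g_2,g_4)\in\GL_2\times\GL_4:\det g_2\det g_4=1\}/\{(t^{-2},t)\} \]
acts on pencils. It has class number $1$ and Tamagawa number $4$. We
recall the following from \cite[Section 2]{BS4}. Over a field $k$ of
characteristic zero, the soluble orbits with invariants $I,J$
correspond to $E(k)/4E(k)$, and have stabiliser $E(k)[4]$. Over $\Q$
the locally soluble orbits correspond to $\Sel_4(E)$, and $G$
represents the image in $\Sel_2(E)$.

A $(2,2)$-form is $F=F_1y_1^2+F_2y_1y_2+F_3y_2^2$, where the $F_i$ are
quadratic forms in $x_1,x_2$. Its discriminants in the two sets of
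variables are binary quartics $G_1=F_2^2-4F_1F_3$ and $G_2$. It has
invariants $u$ and $v$ of degrees $2$ and $3$, where $v$ is the
determinant of the matrix of coefficients; see \cite[Section 6.1]{BH1}
or \cite[Lemma 2.1]{FR}. We put
\[ a(F)=\big(u/4,\ v,\ (u^2-I(G_1))/48\big). \]
Then $E_{a(F)}$ has $c_4=I(G_1)$ and $c_6=J(G_1)/2$. It is the Jacobian
of the curve $F=0$, and $\pm P$ is the difference of the two degree $2$
divisor classes.

A {\em model} is a pair $\mm=(Q,F)$ with $G=G_1$. It is
{\em non-singular} if $a=a(F)$ satisfies $a_3\Delta\ne0$. The group
$\GG=\GG_4\times\PGL_2$ acts on the variety $\MM$ of models, the second
factor acting on $y_1,y_2$. If we view the $F_i$ as linear forms in
$x_1^2,x_1x_2,x_2^2$, then $F_2^2-4F_1F_3$ is a ternary quadratic form,
and to give this form is to give $G_1$ and $u$. So if $a_3\ne0$ the
forms $F$ with given $G_1$ and $a$ are a torsor under $\SO_3=\PGL_2$.
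In particular $\GG$ acts properly on the non-singular models, and a
model has the same stabiliser as its pencil.

A pencil over a field $k$ is {\em regular} if for each
$\theta\in\PP^1(\overline k)$ the form $Q(\theta)$ is, over
$k(\theta)$, the orthogonal sum of a hyperbolic plane and a non-zero
binary form. Over $\R$ this is an open condition. A pencil over $\Z_p$
is regular if its reduction is, and a model is regular if its pencil is.

\begin{thm}\label{min}
Every soluble non-singular model over $\Q_p$ with $a\in\Z_p^3$ is
equivalent to a regular model over $\Z_p$. Every soluble non-singular
model over $\R$ with $a\in[-1,1]^3$ is equivalent to one in a fixed
compact set of regular models.
\end{thm}

\begin{proof}
Let $k=\Q_p$ or $\R$. The curve defined by $Q$ is $E_a$, embedded by
$|3\cdot0_E+X|$ for some $X\in E_a(k)$. We use the construction of
Fisher and Radi\v cevi\'c \cite[Theorem 5.3 and Lemma 5.4]{FR}. The
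bilinear forms
\[ x_2y_1-x_1y_2,\quad (x_3+a_3x_1)y_1-x_2y_3,\quad
   (a_2x_2+a_4x_1)y_1+x_2y_2-x_3y_3 \]
define $E_a\subset\PP^2\times\PP^2$, embedded by
$|3\cdot0_E|\times|2\cdot0_E+P|$. Their determinant with respect to $y$
is the Weierstrass cubic $U(x)$. Using $\SL_3(\Z_p)^2$ or $\SO_3(\R)^2$
we move $X$ to $((0:0:1),(0:0:1))$. The forms become
$L_ix_3+M_iy_3+N_i$, where $L_i,M_i,N_i$ involve only
$x_1,x_2,y_1,y_2$. Then $F'=\det(L\,|\,M\,|\,N)$ is a $(2,2)$-form with
the same $c_4,c_6$ as $E_a$, and with marked point $\pm P$.

Next we unproject, as in \cite{CFS}. Write $U(z)=z_1U_1+z_2U_2$ and put
\[ Q'=(x_1z_2-x_2z_1)z_4+x_1U_1+x_2U_2. \]
This defines $E_a$ embedded by $|3\cdot0_E+X|$. Each member of the
pencil is the sum of a hyperbolic plane and the binary form
$U(tx_1,tx_2,z_3)/t$ in $t,z_3$. A Weierstrass cubic is irreducible
over every field, so this form is non-zero and $Q'$ is regular. For
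fixed $x$, this form and $F'$ are two of the binary forms attached to
the $2\times2\times2$ array $(L,N)$ mod $M$. They therefore have the
same discriminant, and so $(Q',F')$ is a model. The models constructed
in this way, allowing $a_3\Delta=0$, form a compact set of regular
models.

Suppose $c_4c_6\ne0$. Then $a(\pm F')=a$ for one choice of sign. The
pencils $Q$ and $Q'$ define the same curve and have the same
invariants, so are related by some $(g_2,g_4)$ with
$\det g_2\det g_4=\pm1$. After changing the sign of $z_4$ if necessary
they are $\GG_4(k)$-equivalent, and then the models are
$\GG(k)$-equivalent. The case $c_4c_6=0$ follows by taking limits,
since solubility is an open condition and the action is proper.
\end{proof}

The proof also shows that a soluble pencil with the invariants of $E_a$
extends to a model over $k$. So by the Hasse principle for
$\PGL_2$-torsors, if $a_3\ne0$ then each $\xi\in\Sel_4(E_a)$ is
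represented by a unique $\GG(\Q)$-orbit of models.

We say that $\xi$ is {\em generic} if $E_a(\Q)[2]=0$ and the image of
$\xi$ in $\Sel_2(E_a)$ is not a multiple of the image of $P$. In this
case $a_3\ne0$ and the stabiliser is trivial. Neither $G_1$ nor $G_2$
has a rational root \cite[Theorem 3.1]{BH2}. Hence $G$ is irreducible
and $\disc F_1\ne0$.

\begin{thm}\label{count}
The number of pairs $(a,\xi)$ with $a\in\EE(T)$ and $\xi$ generic is at
most $(128+o(1))T^9$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{cor}]
If $E_a(\Q)[2]\ne0$ then $X^3+4a_2X^2+16a_4X+16a_3^2$ has an integer
root. By the divisor bound this happens for $O(T^6)$ curves. For these
$\#\Sel_4\le(\#\Sel_2)^2\lesssim1$ by descent via $2$-isogeny. Any
other curve has at most $2\,\#\Sel_2(E_a)$ elements that are not
generic, and these contribute at most $12$ to the average by
\cite[Theorem 1.1(c)]{BH2}. The generic elements contribute at most
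$16$ by Theorem~\ref{count}. For the corollary, a curve of rank $r$
without $2$-torsion has at least $4^r-2^{r+1}$ generic elements.
\end{proof}

From now on we write $\xi$ for the pair $(a,\xi)$.

\section{Quadratic lattices}\label{sec:lattices}

Let $q=q_0x_1^2+q_1x_1x_2+q_2x_2^2$ be a primitive form over a ring
$k$. The ring $R$ of functions on $\{q=0\}\subset\PP^1$ has basis $1$
and $\omega=q_0x_1/x_2$. For $n\ge1$ the forms of degree $n$ modulo $q$
are an invertible $R$-module $I_n$. In particular $I_1$ consists of all
linear forms. On $R^2\oplus I_1^2=k^8$ we define the $I_1$-valued
hyperbolic form
\[ \Psi_q(b_1,b_2,c_1,c_2)=b_1c_1+b_2c_2. \]
Its Gram matrix over $k$, also denoted $\Psi_q$, consists of two copies
of
\[ \begin{pmatrix}0&\mu\\ \mu^t&0\end{pmatrix},\qquad
   \mu=\begin{pmatrix}x_1&x_2\\-q_1x_1-q_2x_2&q_0x_1\end{pmatrix}. \]
Since $\det\mu=q$ we have
\begin{equation}\label{mf}
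\det\Psi_q=q^4,\qquad q\Psi_q^{-1}=\mathsf J^t\Psi_q\mathsf J,
\end{equation}
where $\mathsf J$ has four diagonal blocks
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. At a root
$\theta$ of $q$ the matrix $\Psi_q(\theta)$ has rank $4$.

Let $H_q\subset\SL_8$ be the restriction of scalars from $R$ of
$\SO(\Psi_q)$. As $q$ varies this is a smooth group scheme over
$\A^3_\Z\setminus0$, and we fix a generator $\omega_q$ for its
invariant differentials of top degree. Counting points mod $p$ gives
\begin{equation}\label{Hvol}
\vol H_q(\Z_p)\ge(1-p^{-2})^4.
\end{equation}

Let $\XX$ be the variety of {\em triples} $(Q,q,r)$ with $r\in I_2$ and
$G=r^2$ in $I_4$. A model gives the triple $(Q,F_1,F_2)$. In
characteristic zero this identifies $\XX$ with the quotient of
$\{F_1\ne0\}\subset\MM$ by the group $N$ of substitutions
$y_1\mapsto y_1+ty_2$. An $8\times4$ matrix $M$, viewed as four
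elements of $R^2\oplus I_1^2$, gives the triple
\[ \pi(M)=(\Psi_q\circ M,\ q,\ {\det}_RM). \]
Where $r$ generates $I_2$, the map $\pi$ is a torsor under $H_q$. By
the Hasse--Minkowski theorem over $R\otimes\Q$, such a triple over $\Q$
with $\disc q\ne0$ lifts to a rational $M$ if it lifts everywhere
locally.

\begin{lemma}\label{lift}
The triple of a regular model over $\Z_p$ with $F_1$ primitive is
$\pi(M)$ for some $M$ over $\Z_p$. A compact set of real triples with
$Q$ regular lifts to a bounded set of real matrices $M$.
\end{lemma}

\begin{proof}
In both cases $R$ is a product of complete local rings, and we may
trivialise $I_1$. By regularity and Hensel's lemma, a change of
variables in $\SL_4(R)$ gives
\[ Q=z_1z_2+b_0z_3^2+b_1z_3z_4+b_2z_4^2, \]
where the $b_i$ generate $R$ and $r^2=b_1^2-4b_0b_2$. Over $\Z_2$, both
$F_2$ and the Pfaffian of the Gram matrix are square roots of $G$ in
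${\mathbb F}_2[x_1,x_2]$. They are therefore equal, and
$r\equiv b_1\pmod{2R}$. So in all cases
\[ \begin{pmatrix}b_0&(b_1+r)/2\\(b_1-r)/2&b_2\end{pmatrix} \]
is a matrix of determinant zero whose entries generate $R$. It is
therefore a column times a row. This factors the binary form into
linear forms with determinant $r$, and gives $M$. Over $\R$ each step
can be performed continuously near a given triple.
\end{proof}

Now let $q$ be a primitive integral form with $\disc q\ne0$. A lattice
$\Lambda\subset\Q^8$ is {\em admissible} if each $\Lambda_p$ is the
image of $\Z_p^8$ under an automorphism of $\Psi_q$. Such automorphisms
are $R$-linear. A {\em configuration} $(q,\Lambda,V)$ consists of an
admissible $\Lambda$ and a primitive sublattice $V$ of rank $4$ such
that
\begin{itemize}
\item[(C1)] the pencil $Q=\Psi_q|_V$ has irreducible quartic $G$;
\item[(C2)] for each $p$, and each root $\theta$ of $q$ over
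$\overline{\mathbb F}_p$, the kernel of $\Psi_q(\theta)$ on
$\Lambda\otimes\overline{\mathbb F}_p$ meets
$V\otimes\overline{\mathbb F}_p$ in dimension at most $1$.
\end{itemize}
If $Q$ is regular at every prime then (C2) is automatic. So is
primitivity, since otherwise $Q$ mod $p$ is a pencil in three
variables, and has a reducible member.

Let $\gamma\in\SL_2(\R)$. For a binary form $\ell$ we write
$|\ell|_\gamma$ for the Euclidean norm of $\gamma\ell$. We put
\[ Z=TY^2=|q|_\gamma,\qquad \tq=\gamma q/Z,\qquad
   \kappa=|\disc\tq|^{1/2}. \]
A {\em frame} is a matrix $\iota\in\GL_8(\R)$ with
$\Psi_\tq\circ\iota=T^{-1/2}\gamma\Psi_q$. One frame $\iota_q$ is given
by identifying the real algebras of $q$ and $\tq$, and acting on $I_1$
by $T^{-1/2}\gamma$. We have
\begin{equation}\label{scale}
|\det\iota|=Y^4,\qquad |\omega_\tq|=Z^6|\omega_q|.
\end{equation}
The first formula follows from \eqref{mf}. For the second, the Lie
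algebra of $H_q$ is $R^4\oplus I_1\oplus I_1^{-1}$, and relative to the
bases for $\tq$ the summands have covolumes $Z^4$, $1$ and $Z^2$.

A frame is {\em bounded} for $(q,\Lambda,V)$ if $Y\ll1$, the lattice
$\iota V$ has covolume $\asymp1$, and $(\tq,\iota V\otimes\R)$ lies in
a fixed compact subset of the open set where the analogue of (C2) holds
over $\C$. A {\em framed configuration} is a configuration together
with $\gamma$ and a bounded frame.

\begin{lemma}\label{dual}
Let $\Lambda^*$ be the dual of $\Lambda$ for the dot product, and put
\[ \Lambda'=\mathsf J\Lambda^*,\qquad V'=\mathsf J(\Lambda^*\cap V^\perp),
 \qquad \iota'=Y\mathsf J\iota^{-t}\mathsf J^{-1}. \]
This is an involution on framed configurations, preserving $G$. If
$\iota'V'$ has successive minima $\lambda'_i$, then those of
$\iota\Lambda/\iota V$ are $\asymp Y/\lambda'_i$.
\end{lemma}

\begin{proof}
By \eqref{mf} the lattice $\Lambda'$ is admissible, $\iota'$ is a
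frame, and the Gram matrices of $\Lambda$ and $\Lambda'$ in dual bases
have product $q$. Jacobi's formula for complementary minors shows that
$G$ is preserved. At a root of $q$ the kernels of these Gram matrices
are the annihilators of each other. Two $4$-dimensional subspaces of an
$8$-dimensional space meet in the same dimension as their annihilators.
This gives (C2) and its analogue over $\C$. Finally $Y^{-1}\iota'V'$ is
isometric to the dual of $\iota\Lambda/\iota V$, and the latter has
covolume $\asymp Y^4$.
\end{proof}

We write $\lambda_1\le\cdots\le\lambda_4$ for the minima of $\iota V$,
and $s^{-1}$ for the least value of $|\ell|_\gamma$ on non-zero
integral linear forms. A framed configuration {\em represents} $\xi$ if
$\xi$ has an integral model $(\Psi_q|_V,F)$ with $F_1=q$ and
$|F_2|_\gamma\ll T$. Since $G$ has at most four square roots modulo
$q$, a configuration represents $O(1)$ elements $\xi$.

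\section{The cusp}\label{sec:cusp}

\begin{thm}\label{cusp}
For each $\eta>0$ there exists $\delta>0$ such that only
$O(T^{9-\delta})$ generic $\xi$ are represented by a framed
configuration with
\[ \max(s,\ 1/\lambda_1,\ 1/\lambda'_1,\ 1/Y,\ 1/\kappa)\ge T^\eta. \]
\end{thm}

Acting by $\SL_2(\Z)$, and changing $\gamma$ by a bounded matrix, we
may assume $\gamma$ is diagonal, with $|x_1|_\gamma=s$ and
$|x_2|_\gamma=1/s$ for some power of two $s\ge1$. The substitutions
\begin{equation}\label{shear}
x_1\mapsto x_1+tx_2,\qquad |t|\le s^2,
\end{equation}
change norms by bounded factors, and give distinct forms $q$.

Let $v_1,\ldots,v_4$ be a basis for $V$ with
$|\iota v_i|\asymp\lambda_i$. Then
$|Q_{ij}|_\gamma\ll w_{ij}:=T^{1/2}\lambda_i\lambda_j$. Since
$G(1,0)\ne0$, and $w_{14}w_{23}\asymp T$, we have
\begin{equation}\label{anti}
s\ll w_{14},w_{23}\ll T/s.
\end{equation}
We also have $1\ll\kappa Z\ll Z\ll T$. We restrict $Y$ and $\kappa$ to
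dyadic intervals.

There are $O(Z^3s^2)$ possible forms $q$. Let $f$ be the conductor of
$R$. An irreducible $q$ is determined up to $\lesssim1$ choices by
$q_1$ and $\disc q$. Hence
\begin{equation}\label{irr}
\sum_{q\text{ irreducible}}f\lesssim\kappa^2Z^3.
\end{equation}
If $q=\ell\ell'$ then $f$ is the absolute value of the determinant of
$\ell$ and $\ell'$. When $|\ell|_\gamma\asymp h$, the numbers of
choices for $\ell$, then $f$, and then $\ell'$ are
\begin{equation}\label{red}
O(1+h^2),\qquad O(\kappa Z),\qquad O(1+Z/h^2).
\end{equation}
Taking $\ell$ to be the shorter factor, we see that there are
$\lesssim\kappa Z^2s^2$ reducible forms $q$.

A framed configuration is {\em special} if its curve has a rational
point whose tangent line lies in the quadric $Q(\theta)$, where
$\theta$ is the root of a primitive linear form $\ell$ with
$|\ell|_\gamma\le T^{21/20}/s$. We always represent a rational root by
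a primitive integer vector.

\begin{lemma}\label{special}
The number of generic $\xi$ represented by a framed configuration that
is special, or has special dual, is $\lesssim T^{43/5}$.
\end{lemma}

\begin{proof}
Projection from the tangent line identifies the special curve with
$z^2=G$. The point lies over $\theta$, and the hyperplane class is twice
this point plus a fibre. So $G(\theta)$ is a square, and $(F,\theta)$
determines the special pencil up to $\GL_4(\Q)$, scalars and $O(1)$
choices. The dual pencil and $q$ determine the original pencil over
$\Q$. So in either case $(F,\theta)$ determines $O(1)$ elements $\xi$.

We have $|F_2|_\gamma\ll T$ and $|F_3|_\gamma\ll T/Y^2$. Using
\eqref{shear} and the action of $N(\Z)$, each $\xi$ gives
$\gg s^2Y^{-2}$ pairs $(F,\theta)$ with these bounds. There are
$\lesssim Z^2s^2\cdot T^3\cdot(T/Y^2)^3$ pairs with $q(\theta)=0$, and
these contribute $\lesssim T^8$.

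Suppose $q(\theta)\ne0$ and $|\ell|_\gamma\asymp h$. For $X\gg T$, the
number of quadratic forms of norm $O(X)$ with a given value at $\theta$
is
\begin{equation}\label{fibre}
\ll(1+X/(hs))(1+Xs/h)\ll T^{1/10}X^2/h^2.
\end{equation}
The integers $F_2(\theta)\pm\sqrt{G(\theta)}$ are $O(Th^2)$, as is
$q(\theta)$, and $q(\theta)$ divides their product. So there are
$\lesssim T^2h^4/|q(\theta)|$ choices for them. They determine
$F_2(\theta)$ and $F_3(\theta)$. By \eqref{fibre} the number of pairs
is $\lesssim T^{31/5}Y^{-4}\Sigma$, where
$\Sigma=\sum_{q,\theta}|q(\theta)|^{-1}$.

A form $q$ takes a given non-zero value $\lesssim1$ times in our range
\cite[Lemma 3.5]{VW}, so $\Sigma\lesssim s^2Z^3$. Fixing $\theta$ first
and using \eqref{fibre} gives $\Sigma\lesssim s^2T^{21/10}$. Therefore
$\Sigma\lesssim s^2ZT^{7/5}$. Dividing by $s^2Y^{-2}$ gives the result.
\end{proof}

\begin{lemma}\label{nonspecial}
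If a framed configuration is not special, and $T$ is large, then
$(Q_{11},Q_{12})\ne(0,0)$, and so $w_{12}\gg1/s$. If moreover
$Q_{11}=0$ then $T^{5/2}\lambda_1^2\gg T^{21/20}/s$.
\end{lemma}

\begin{proof}
Suppose $Q_{11}=0$, so that $v_1$ is on the curve. If the tangent line
is spanned by $v_1$ and $t\in V$, then $Q(t)$ is a non-zero multiple of
$\ell$. If $Q_{12}=0$ we may take $t=v_2$, and then
$|\ell|_\gamma\ll w_{22}\ll T/s$ by \eqref{anti}. In general we may take
\[ t=[Q_{13},Q_{14}]v_2+[Q_{14},Q_{12}]v_3+[Q_{12},Q_{13}]v_4, \]
where the brackets are determinants. Then $|\iota t|\ll T\lambda_1$ and
$|\ell|_\gamma\ll T^{5/2}\lambda_1^2$.
\end{proof}

We now assume that neither the configuration nor its dual is special.
By \eqref{anti} and Lemma~\ref{nonspecial} the $\lambda_i$ and
$\lambda'_i$ lie between fixed powers of $T$, and we restrict them to
dyadic intervals. Our plan is to recover $\Lambda$ from the Gram matrix
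of $v_1$, $v_2$ and a long auxiliary vector. Let $W=T^C$ for a large
constant $C$.

\begin{lemma}\label{aux}
There are $\gtrsim W^8Y^{-4}$ vectors $u\in\Lambda$ with
$|\iota u|\ll W$ such that:
\begin{enumerate}
\item The Gram matrix of $v_1,v_2,u$ has rank at least $2$ modulo every
maximal ideal of $R$.
\item At each root of $\tq$, the Gram matrix of
$\iota v_1/\lambda_1,\iota v_2/\lambda_2,\iota u/W$ has a $2\times2$
minor of size $\gg1$.
\item At each root $\theta$ of $q$ the vectors $v_1,v_2,u$ are
independent, and their Gram matrix is non-singular unless
$\Psi_q(\theta)$ vanishes on the span of $v_1,v_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=6\Res(q,G)$. By (C2), at any maximal ideal one of $v_1,v_2$,
say $v$, is non-zero. The Gram determinant of $v,u$ is then a non-zero
quadratic form in $u$, and so is non-zero for at least a quarter of the
residue classes. Thus (i) holds at the primes dividing $n$ for a
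proportion $\gtrsim1$ of the classes mod $n$. Likewise, since the frame
is bounded, (ii) holds on a ball of radius $\gg W$. As $C$ is large
this gives $\gtrsim W^8Y^{-4}$ vectors, and a negligible number of them
lie on any proper subvariety of bounded degree.

Away from $n$ the $v_i$ are an $R$-basis for $\Lambda$. Write
$u=\sum u_iv_i$, where we may assume $u_4$ has non-zero norm. At a
maximal ideal prime to $n$, condition (i) can only fail if $u_3$ and
$u_4$ both vanish. We replace $u$ by $u+tnv_3$. Each prime $p\nmid n$
dividing the norm of $u_4$ excludes at most two classes for $t$ mod $p$.
By the sieve of Eratosthenes some $t\lesssim1$ is allowed. This gives
(i) at a cost $\lesssim1$ in the number of vectors. Finally (iii) holds
outside a proper subvariety.
\end{proof}

We call the exception in (iii) the {\em degenerate case}. Since the
curve contains no line, it occurs for at most one root $\theta$, which
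is therefore rational.

\begin{lemma}\label{mult}
Fix $q$ and $v_1,v_2,u\in\Q^8$, and consider the framed configurations
in which they occur as in Lemma~\ref{aux}.
\begin{enumerate}
\item The frames fall into $\lesssim1/\kappa$ classes, such that two
frames in the same class differ by a bounded matrix.
\item In the non-degenerate case there are $\lesssim f$ lattices
$\Lambda$. If $q$ has a rational root, at which the Gram determinant of
$v_1,v_2,u$ is $d$, then there are $\lesssim\gcd(f,d)$.
\item In the degenerate case, with $\theta$ the root of $\ell$ and
$|\ell|_\gamma\asymp h$, there are $\lesssim\sum_{k\ll Th^2}\gcd(f,k)$
lattices $\Lambda$, the sum being over positive integers.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\widetilde R$ be the real algebra of $\tq$, normed using the
basis $1,\omega$. By Lemma~\ref{aux}(ii), two bounded combinations of
$v_1/\lambda_1,v_2/\lambda_2,u/W$ span an $\widetilde R$-module $\Pi$
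whose Gram determinant has bounded inverse. We divide the frames into
$O(1)$ classes, in each of which the images of these two vectors are
close. By the proof of Witt's theorem using reflections, we may
multiply the frames in a class by bounded automorphisms so that they
agree on $\Pi$. After a further finite division they have the form
$\iota\exp(zX)$ with $z\in\widetilde R$. Here $X$ generates the Lie
algebra of $\SO(\Pi^\perp)$, the matrix $\iota X\iota^{-1}$ is bounded,
and its non-zero eigenvalues have size $\asymp1$.

At each root let $e$ be the vector orthogonal to $\Pi$ in the span of
the three normalised vectors, scaled so that its largest coefficient is
$1$. It is bounded in every frame. If $e$ is not isotropic, its norm is
at least $T^{-O(1)}$, since the Gram determinant is an integral cubic
form not vanishing at this root. If $e$ is isotropic then it lies in the
span of $v_1,v_2$, and has length at least $T^{-O(1)}$ in every frame,
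since $G(\theta)\ne0$. In either case the eigenvalues of $\exp(zX)$ are
at most $T^{O(1)}$. So we may take both complex values of $z$ to be
$O(\log T)$. The two values of $\omega$ differ by $\kappa$, so these $z$
are covered by $O(\kappa^{-1}\log^2T)$ unit balls.

(ii) and (iii). By Lemma~\ref{aux}(i) the $R_p$-span of $v_1,v_2,u$ is
$\Pi\perp R_pe$, with $\Pi$ unimodular of rank $2$. So
$\Lambda_p=\Pi\perp L$, where $L\subset\Pi^\perp$ contains $e$, and is
isometric to $\Pi(-1)$ by Witt cancellation. Let $O$ be the maximal
order. Over a discrete valuation ring the unimodular lattices in a
plane are unique if it is anisotropic, and otherwise form a chain
$\mathfrak p^j\oplus\mathfrak p^{-j}$. So at each prime $\mathfrak p$ of
$O$ where $e$ is not isotropic there are at most
$1+v_{\mathfrak p}(\Psi_q(e))$ choices for $OL$. The product of these
numbers is $\lesssim1$.

If $\theta$ is rational, let $k_p$ be the largest power of $p$ dividing
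$e$ in the $\theta$-component of $OL$, and put $k=\prod k_p$. In the
non-degenerate case $k$ divides $d$. In the degenerate case $k$
determines the $\theta$-component of $O\Lambda$. Moreover $e$ is then,
at $\theta$, a primitive vector in $\Z_pv_1+\Z_pv_2$. So $k$ divides the
index of $V$ in this component, which is $|G(\theta)|^{1/2}\ll Th^2$.

It remains to count the $L$ with given $OL$, for $p\mid f$. Let $f_p$
be the $p$-part of $f$. Up to a bounded factor, they are indexed by
$\SO(L)(O_p)/\SO(L)(R_p)$. Since $\SO(L)$ is a one-dimensional torus,
this group has order $O(f_p)$. If $O=\Z\times\Z$ then $L$ is obtained
by gluing the two components of $OL$ by an isometry mod $f_p$. This
isometry must take one component of $e$ to the other, which leaves
$O(\gcd(f_p,k_p))$ choices.
\end{proof}

We write $s=T^\sigma$, $\lambda_i=T^{\alpha_i}$,
$\lambda'_i=T^{\beta_i}$, and put $\rho=\frac12-\sigma$ and
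$\rho'=\frac12+\sigma$. By \eqref{anti} and Lemma~\ref{nonspecial}, up
to errors $O(1/\log T)$ we have $0\le\sigma\le\frac12$ and
\begin{equation}\label{poly}
\alpha_1\le\cdots\le\alpha_4,\quad \textstyle\sum\alpha_i=0,\quad
|\alpha_2+\alpha_3|\le\rho,\quad -\alpha_1-\alpha_2\le\rho',
\end{equation}
and likewise for $\beta$. We put
\begin{gather*}
e=-\alpha_1-\alpha_2,\qquad m=\min(-2\alpha_1,\rho),\qquad
m'=\min(-2\alpha_1,\rho'),\\
n=\min(-2\alpha_2,\rho),\qquad
L_k=\textstyle\sum_i\max(0,-\alpha_k-\beta_i),\\
D(\alpha,\beta)=L_3+L_4-2\sigma-\min(e,\rho)-m-m'-n.
\end{gather*}

\begin{lemma}\label{bound}
The number of $\xi$ represented with given $s,Y,\kappa,\alpha,\beta$ is
\[ \lesssim\Theta\,T^{9+D(\alpha,\beta)},\qquad\text{where}\quad
   \Theta=\kappa Y^2+s^2/T+(1+w_{11}/s)^{-1}\ll1. \]
The same holds with the configuration and its dual exchanged.
\end{lemma}

\begin{proof}
We count tuples $(q,\Lambda,v_1,v_2,u,V)$ up to automorphisms of
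$\Psi_q$. A configuration has $O(1)$ automorphisms. So by
\eqref{shear}, the substitutions $v_2\mapsto v_2+tv_1$ and
Lemma~\ref{aux}, each $\xi$ gives
\begin{equation}\label{over}
\gtrsim s^2(\lambda_2/\lambda_1)W^8Y^{-4}
\end{equation}
tuples. By Witt's theorem $v_1,v_2,u$ are determined up to automorphism
by $q$ and their Gram matrix. The number of Gram matrices is
$O(\mathcal B)$, where
\[ \mathcal B=T^3W^8\lambda_1^2\lambda_2^2
   \prod_{1\le i\le j\le2}(1+w_{ij}/s)(1+w_{ij}s). \]
We claim there are $\lesssim TZ^2\Theta\mathcal B$ choices for $q$, the
Gram matrix, $\Lambda$ and the class of the frame. We use
Lemma~\ref{mult}, and the fact that $\gcd(f,k)$ has average
$\lesssim1$ over $f\ll\kappa Z$, for any fixed non-zero integer
$k=T^{O(1)}$.

\medskip
\noindent{\bf Case 1.} The form $q$ is irreducible. By \eqref{irr} the
number is $\lesssim\kappa Z^3\mathcal B$.

\medskip
\noindent{\bf Case 2.} The form $q$ is reducible and we are in the
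non-degenerate case. We choose the Gram matrix, then the shorter factor
$\ell$, then $f$ and $\ell'$. By \eqref{red} the number is
$\lesssim Z^2s^2\mathcal B$.

\medskip
\noindent{\bf Case 3.} We are in the degenerate case. By \eqref{red},
the choices other than the Gram matrix contribute
\[ \lesssim(1+h^2)Z(1+Z/h^2)Th^2\ll TZ^2\max(1,h^4). \]
The forms $Q_{11},Q_{12},Q_{22}$ are multiples of $\ell$, so each has
$O(1+w_{ij}/h)$ values. As $h\gg1/s$ this saves a factor $1+w_{11}/s$
in $\mathcal B$. By Lemma~\ref{nonspecial} we have
$w_{22}\ge w_{12}\gg h$. So if $h\ge1$ then $Q_{12}$ and $Q_{22}$ each
save a factor $h^2$. This proves the claim.

\medskip
It remains to choose $V$. Fix one possible $V$ and its frame $\iota$.
By Lemma~\ref{dual}, the vectors of $\iota\Lambda$ of length
$O(\lambda_3)$ have $O(\prod_i(1+\lambda_3\lambda'_i/Y))$ images modulo
$\iota V$, and each image has $O(1)$ such lifts modulo $v_1,v_2$. This
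bounds the choices for $v_3$ modulo $v_1,v_2$. Repeating the argument
with $v_3$ fixed, the number of $V$ is
\[ \ll Y^{-8}\prod_{k=3,4}\prod_i(1+\lambda_k\lambda'_i)
   \asymp Y^{-8}T^{4e+L_3+L_4}. \]
By \eqref{poly} the product over $i,j$ in $\mathcal B$ is $T$ to the
power $3-m-m'-\min(e,\rho)-e-n+2\alpha_2$. Multiplying our bounds and
dividing by \eqref{over} gives the result. A configuration is
determined by its dual, so we may equally count duals.
\end{proof}

\begin{lemma}\label{LP}
If $\alpha$ and $\beta$ satisfy \eqref{poly} then
$\min(D(\alpha,\beta),D(\beta,\alpha))\le0$. If equality holds then
$\sigma=0$, and either $\alpha=\beta=0$ or one of $\alpha,\beta$ is
$\alpha^*=(-\frac34,\frac14,\frac14,\frac14)$.
\end{lemma}

\begin{proof}
We may assume $\alpha_1\le\beta_1$. Put $P_j=-\sum_{i\le j}\beta_i$, so
that $L_k=\max_j(P_j-j\alpha_k)$. We have
\[ P_0=P_4=0,\qquad P_1\le-\alpha_1,\qquad P_2\le m',\qquad
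   P_3\le-\alpha_1+m. \]
Put $c=\alpha_2+\alpha_3=-\alpha_1-\alpha_4$. It follows from
\eqref{poly} that
\[ -2\alpha_3\le n,\qquad |n|,c\le\min(e,m),\qquad
   -\alpha_1-\alpha_3\le e\le\min(m',2\alpha_4). \]
The terms $j=0,\ldots,4$ of $L_3$ are therefore at most
$0,e,m'+n,e+m+n,2n$. Those of $L_4$ are at most
$0,c,\min(2c,m'-e),m+c-2\alpha_4,0$. Hence
\[ L_3\le n+\max(e+m,m'),\qquad L_4\le\min(e+m,m'). \]
Since $e\le\rho'$ we have $2\sigma+\min(e,\rho)\ge e$. Therefore
$D(\alpha,\beta)\le0$.

Suppose $D(\alpha,\beta)=0$. If $\alpha=0$ then $\beta=0$ and
$\sigma=0$. Otherwise $e>0$, either $\sigma=0$ or $e=\rho'$, and some
term $j\in\{1,2,3\}$ of $L_4$ equals $\min(e+m,m')$. If $j=2$ then
$m'\ge2e+m$. This forces $\sigma>0$, so $e=\rho'\ge m'$, a
contradiction. If $j=1$ then $c=e=m=m'$, and this gives $\sigma=0$ and
$\alpha=\alpha^*$. If $j=3$ then $c=2\alpha_4$, $\beta_1=\alpha_1$ and
$\beta_2+\beta_3=-m'<0$. We note that both surviving cases have
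$\alpha_2>0$. In the case $j=3$ we may repeat the argument with
$\alpha$ and $\beta$ exchanged, and since $\beta_2<0$ we get
$D(\beta,\alpha)<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cusp}]
We may assume $\eta$ is small. After applying Lemma~\ref{special} there
are $\lesssim1$ dyadic ranges to consider. If $(\sigma,\alpha)$ is near
$(0,\alpha^*)$ then $w_{11}s$ is near $T^{-1}$, so $Q_{11}=0$, and
$T^{5/2}\lambda_1^2$ is near $T$. So Lemma~\ref{nonspecial} excludes a
fixed neighbourhood of this point, and likewise for $\beta$. By
Lemmas~\ref{bound} and~\ref{LP} and compactness, we save a power of $T$
unless $\sigma,|\alpha_i|,|\beta_i|<\eta/2$. In the remaining case
$\min(Y,\kappa)\le T^{-\eta}$, and then $\Theta\ll T^{-\eta}$.
\end{proof}

\section{Equidistribution}\label{sec:equi}

Let $S$ be a finite set of places containing $2$ and $\infty$. We write
$\Z_S=\prod_{p\in S}\Z_p$ and $\Q_S=\prod_{v\in S}\Q_v$. We give the
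space $\Z_S^{35}\times\R^{35}$ of pairs $(q,M)$ the measure
$d\nu=|q|_\infty^{-2}\,dq\,dM$. Let $\Phi\ge0$ be a bounded function on
this space that has compact support and is continuous almost
everywhere.

Let $g=(\gamma,g_4)\in\SL_2(\R)\times\SL_4(\R)$, and let $q$ be a
primitive integral form with $\disc q\ne0$. An element $h\in H_q(\A)$
gives an admissible lattice $\Lambda=h\Z^8$ and a frame
$\iota=\iota_qh_\infty^{-1}$. We put
\[ \vartheta_q(h)=\sum_{\substack{M\in\Lambda^4\\ \operatorname{rank}M=4}}
 \Phi\big((q,h_p^{-1}M)_{p\in S},\ (\gamma q/T,\ \iota Mg_4)\big). \]
We define $dh$ using $\omega_q$ at the finite places and $\omega_\tq$
at infinity. We say that $(q,h)$ is {\em shallow} if $Y$, $\kappa$ and
the first minimum of $\iota\Lambda$ are all at least $T^{-\eta}$.

\begin{thm}\label{equi}
If $\eta>0$ is sufficiently small then, uniformly for
$\|g\|\le T^\eta$,
\[ \sum_q\int_{\substack{H_q(\Q)\backslash H_q(\A)\\ (q,h)\text{ shallow}}}
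  \vartheta_q(h)\,dh\le2T^9\int\Phi\,d\nu+o(T^9). \]
\end{thm}

We use the following case of \cite[Theorem 1.2]{W}. Let
$\Gamma\subset\SL_8(\Z)$ be a congruence subgroup and
$X=\Gamma\backslash\SL_8(\R)$. The height of $\Gamma g$ is the
reciprocal of the first minimum of $g^{-1}\mathfrak{sl}_8(\Z)g$. Let
$\mathcal S_d$ be the $L^2$ Sobolev norm of order $d$, weighted by
$(1+\text{height})^d$.

\begin{thm}[Wieser]\label{wieser}
Let $H\subset\SL_8(\R)$ be connected and semisimple, without compact
factors. There exist $\delta,d>0$, independent of $\Gamma$, with the
following property. Let $\Gamma gH$ be a periodic orbit containing a
point of height at most $B$. Suppose that
$g^{-1}(\operatorname{Lie}\mathbf L\cap\mathfrak{sl}_8(\Z))g$ has
covolume at least $D$ for every proper connected $\Q$-subgroup
$\mathbf L\supset gHg^{-1}$ whose radical is unipotent. Then the mean
values of $\psi\in C_c^\infty(X)$ on $\Gamma gH$ and on $X$ differ by
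$O_{H,\Gamma}(D^{-\delta}B\,\mathcal S_d(\psi))$.
\end{thm}

\begin{lemma}\label{inter}
Let $\mathbf L\subset\SL_8$ be a proper connected $\Q$-subgroup that
contains $H_q$ and whose radical is unipotent. Then $\mathbf L$ fixes a
non-zero quadratic form or alternating $4$-form. If such a form is
integral on $\Lambda$, and $\|\gamma\|\le T^\eta$, then in the frame
$\iota$ it has norm at least $T^{1/2-O(\eta)}$.
\end{lemma}

\begin{proof}
Over $\C$ the group $H_q=\SO_4\times\SO_4$ acts on a sum
$N_1\oplus N_2$ of two standard representations. If $\mathbf L$ is
reducible then it preserves some $N_i$. Having no characters, it fixes
the volume form on the quotient. Otherwise $\mathbf L$ is semisimple of
rank at least $4$, and so has type $A_1\times A_3$, $C_4$ or $D_4$. The
first of these does not contain $A_1^4$. The second is impossible since
$H_q$ fixes no alternating $2$-form. The third fixes a quadratic form.

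The invariant quadratic forms and alternating $4$-forms of $H_q$ are
$\phi\circ\Psi_q$ and $\phi\circ\det_R$, where $\phi$ is a linear
functional on $I_1$ or $I_2$. The values of $\Psi_q$ and $\det_R$ on
$\Lambda$ generate $I_1$ and $I_2$, so $\phi$ is integral. The frame
multiplies these values by $T^{-1/2}\gamma$ and $T^{-1}\gamma$, and the
bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equi}]
The measure $\nu$ is locally finite. Approximating from above, we may
assume that $\Phi$ is smooth in the real variables, and periodic with
some modulus $n$ in the others. Let $\Gamma=\Gamma(n)$.

Fix $q$. The quotient $H_q(\Q)\backslash H_q(\A)$, taken modulo a small
compact open subgroup, is a finite union of periodic orbits of
$H_q(\R)^\circ$. On each of these, choosing a basis for $\Lambda$ makes
$Y^{-1/2}\iota\Lambda$ a point of $X$, and makes $\vartheta_q$ the
restriction of a function on $X$. By Siegel's mean value theorem, in its
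adelic form \cite{We}, this function has mean value
\[ Y^{-16}\int\Phi\big((q,M_S),(\gamma q/T,M_\infty)\big)\,dM. \]
We multiply it by a smooth cut-off equal to $1$ at the shallow points,
to get a function $\psi$ with $\mathcal S_d(\psi)\ll T^{O(\eta)}$.

The group $H_\tq(\R)^\circ$ is conjugate, by a matrix of norm
$\kappa^{-O(1)}$, to one of the two fixed groups
$\SO(2,2)^\circ\times\SO(2,2)^\circ$ and $\SO_4(\C)$. We make this
conjugation, at a cost of $T^{O(\eta)}$. We need only consider orbits
containing a shallow point, and then $B\ll T^{O(\eta)}$. If a subgroup
$\mathbf L$ as in Theorem~\ref{wieser} has covolume $D$, then its Lie
algebra has an integral basis of size $(DT^\eta)^{O(1)}$. By Cramer's
rule the form in Lemma~\ref{inter} may be chosen integral and of this
size. Hence $D\gg T^c$ for an absolute constant $c>0$, once $\eta$ is
small. So Theorem~\ref{wieser} applies with error
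$O(T^{-c\delta+O(\eta)})$.

The group $\SO_4$ has Tamagawa number $2$ over every number field
\cite{We}. So by \eqref{scale} the total volume is $2Z^6$ if $q$ is
irreducible, and $4Z^6$ otherwise. There are only $O(T^{2+O(\eta)})$
reducible $q$, and these are negligible. An irreducible $q$ contributes
at most
\[ 2T^6Y^{-4}\int\Phi\,dM+O(T^{6-c\delta+O(\eta)}). \]
Since $Y^2=|\gamma q/T|$, the sum over $q$ is a Riemann sum for
$2T^9\int\Phi\,d\nu$, with mesh $T^{-1+O(\eta)}$ and with some terms
omitted.
\end{proof}

\section{The counting theorem}\label{sec:count}

In this section we prove Theorem~\ref{count}. We fix invariant
differentials of top degree on $\GG_4$, $\PGL_2$ and $N$. The
non-singular models with given $a$ form a geometric orbit of $\GG$ with
finite stabiliser, so $dg\,da$ is a volume form on $\MM$. On $\XX$ we
have the form $\omega_\XX=dq\,dM/\omega_q$.

\begin{lemma}\label{forms}
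The forms $dg\,da$ and $dn\wedge\omega_\XX$ agree up to a non-zero
rational constant.
\end{lemma}

\begin{proof}
We compare both with $dQ\,dF/dG$, ignoring constants. We have
$dQ=dg_4\,dI\,dJ$ by \cite[Section 3.3]{BS4}. The description of $F$ as
a point of an $\SO_3$-torsor gives $dF=dk\,dG\,du/v$, where
$k\in\PGL_2$. Since $J$ is a non-zero multiple of $v^2$ plus a
polynomial in $u$ and $I$, we get $dQ\,dF/dG=dg\,da$.

For fixed $q$ the derivative of $G$ is
$(\dot F_2,\dot F_3)\mapsto2F_2\dot F_2-4q\dot F_3$. Its kernel is
tangent to the $N$-orbit, and the resulting Koszul complex has
determinant $\Res(q,F_2)$. So $dQ\,dF/dG=dn\,dq\,dQ/\Res(q,r)$. Finally
$dQ/\Res(q,r)$ and $dM/\omega_q$ transform by the same character of
$\GL_4(R)$, which acts transitively. Their ratio is therefore a unit on
$\A^3\setminus0$, and so is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
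Fix $\varepsilon>0$. We choose $S$ so that the constant in
Lemma~\ref{forms} is an $S$-unit, and the products over $p\notin S$ of
$\vol\GG_4(\Z_p)$, $\vol\PGL_2(\Z_p)$ and $(1-p^{-2})^4$ are
$1+O(\varepsilon)$.

\medskip
\noindent{\bf Step 1.} We define a weight on models. By
Theorem~\ref{min} there is a function $\varphi\ge0$ on $\MM(\Q_S)$,
supported on a compact set of models that are integral and regular at
the primes in $S$ and regular at infinity, such that
\[ \int_{\GG(\Q_S)}\varphi(g^{-1}\mm)\,dg \]
is $1$ if $\mm$ is non-singular and soluble with
$a\in\Z_S^3\times[-1,1]^3$, and is $0$ otherwise. Indeed we take a
continuous cut-off and divide it by its orbital integral. Since the
action is proper, $\varphi$ is continuous away from $a_3\Delta=0$ and
the boundary of the box. Convolving with a continuous function on
$\GG_4(\Z_S)\times\GG_4(\R)$, we may assume that $\varphi$ is
$\GG_4(\Z_S)$-invariant and has bounded integrals over
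$\PGL_2(\Q_S)$-orbits. Since
$\#(E(\Q_v)/4E(\Q_v))=|4|_v^{-1}\#E(\Q_v)[4]$, the product formula gives
\[ \int\varphi\,dg\,da=8. \]

\medskip
\noindent{\bf Step 2.} We define a weight on triples. There is a
continuous non-increasing function $w_0\ge0$ of compact support, such
that the sum of $w_0(|e|)$ over the primitive vectors $\pm e$ of a
unimodular plane lattice is always at least $1$, and has mean value at
most $1+\varepsilon$. Indeed a narrow bump at $0$ deals with the
lattices outside a compact set, and for the rest we use the asymptotic
count of primitive vectors in a large disc.

Write $k\in\PGL_2(\Q_S)$ as $ndk_0$, where $n\in N(\Q_S)$, $k_0$ is in
the standard maximal compact subgroup, and $d$ takes $(F_1,F_2,F_3)$ to
$(tF_1,F_2,F_3/t)$. Put $w(k)=w_0(|t|_S^{1/2})$. Let $B$ be the Borel
subgroup containing $N$. Then
\begin{equation}\label{eis}
\sum_{b\in B(\Z[1/S])\backslash\PGL_2(\Z[1/S])}w(bk)\ge1,
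\end{equation}
with mean value at most $1+\varepsilon$. The function
$\int\varphi(k^{-1}\mm)w(k)\,dk$ depends only on the triple $(Q,q,r)$ of
$\mm$, and is unchanged when $q$ is multiplied by an $S$-unit. Since
$w_0$ is non-increasing, it does not decrease when $q$ is divided by an
integer prime to $S$. Let $\Omega$ be its restriction to the triples
with $q$ primitive at the primes in $S$. These triples cover the
quotient by the $S$-units twice, and $\PGL_2$ has Tamagawa number $2$.
So Lemma~\ref{forms} gives
\begin{equation}\label{mass}
\tfrac12\int_{\XX(\Q_S)}\Omega\,|\omega_\XX|\le16+O(\varepsilon).
\end{equation}

The function $\Omega$ is bounded and continuous almost everywhere. If
$\mm=k\mm_0$ contributes to it, with $\varphi(\mm_0)\ne0$, then
primitivity forces $|t|_p\ge1$ for $p\in S$, and so $|t|_\infty\ll1$.
Hence at each $p\in S$ the triple comes from a regular integral model.
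At infinity $Q$ lies in a compact set of regular pencils, $q$ is
bounded, and $r$ is represented by a bounded form $F_2$.

\medskip
\noindent{\bf Step 3.} We unfold. Let $\xi$ be generic with
$a\in\EE(T)$. Since $\GG$ has class number $1$, Theorem~\ref{min} gives
a model for $\xi$ that is regular at every prime. We rescale models and
triples at infinity by $(Q,F)\mapsto(T^{-1/2}Q,T^{-1}F)$, so that the
orbital integral of $\varphi$ at this model is $1$. We insert
\eqref{eis}, divide each resulting form $q$ by its content, and fold
the integral over $\GG_4(\Q_S)$ modulo $\GG_4(\Z[1/S])$. As the
stabiliser is trivial, this gives
\begin{equation}\label{one}
1\le\tfrac12\vol\GG_4(\Z_S)\int_{\mathcal F}\sum_{\mathbf t}
   \Omega(g^{-1}\mathbf t)\,dg.
\end{equation}
Here $\mathcal F$ is a fundamental domain for
$\GG_4(\Z)\backslash\GG_4(\R)$, contained in the image of a Siegel set
in $\SL_2(\R)\times\SL_4(\R)$. The sum is over the triples of those
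integral models for $\xi$ that are regular at every prime and have
$F_1$ primitive. We have
$\vol\GG_4(\Z_S)\vol\mathcal F=4+O(\varepsilon)$.

\medskip
\noindent{\bf Step 4.} We pass to lattices. At infinity we use the map
$\pi$ and the group attached to $\tq=q/|q|$. By Lemma~\ref{lift}, every
triple on which $\Omega$ is non-zero lifts to a fixed compact set of
matrices, integral at $S$. Let $\chi$ be a continuous cut-off equal to
$1$ on a neighbourhood of this set and supported on integral matrices,
and put
\[ \Phi(q,M)=\Omega(\pi(M))\,\chi(M)\Big/\int_{H_q(\Q_S)}\chi(h^{-1}M)\,dh. \]
The denominator is bounded below where $\Omega\ne0$, and is continuous
where $r$ is invertible. So $\Phi$ satisfies the hypotheses of
Section~\ref{sec:equi}. Its orbital integrals are $\Omega$, and by
\eqref{scale} we have $\int\Phi\,d\nu=\int\Omega\,|\omega_\XX|$.

A triple $\mathbf t$ contributing to \eqref{one} lifts everywhere
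locally by Lemma~\ref{lift}, and so is $\pi(M)$ for a unique
$H_q(\Q)$-orbit of rational matrices. We form $\vartheta_q$ using
$g^{-1}$. By Lemma~\ref{lift} and \eqref{Hvol}, this orbit contributes
at least $(1-O(\varepsilon))\Omega(g^{-1}\mathbf t)$ to
$\int\vartheta_q\,dh$.

Each non-zero term in this contribution is a framed configuration
representing $\xi$, with $V=M\Z^4$. We fix $\eta$ as in
Theorem~\ref{equi}, and discard the $O(T^{9-\delta})$ elements given by
Theorem~\ref{cusp} for a sufficiently small multiple of $\eta$. For the
remaining $\xi$ we have $\|g^{-1}\|\le T^\eta$, since $g$ is in a Siegel
set. Moreover $(q,h)$ is shallow, since by Lemma~\ref{dual} the first
minimum of $\iota\Lambda$ is $\gg\min(\lambda_1,Y/\lambda'_4)$. We now
sum \eqref{one} over these $\xi$, and apply Theorem~\ref{equi} and
\eqref{mass}. Their number is at most
\[ (1+O(\varepsilon))\cdot4\cdot2\cdot16\,T^9+o(T^9). \]
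Since $\varepsilon$ is arbitrary, this completes the proof.
\end{proof}

\begin{Remark}\label{lower}
At the primes outside $S$ we have ignored local solubility, and the
possibility that an orbit has several integral models. To prove
equality in Theorem~\ref{main} by this method one would need to show
that few of the triples counted have discriminant divisible by the
square of a large prime. One would also need the exact $2$-Selmer
average.
\end{Remark}

\end{document}
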